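\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\sh}{\mathbf{s}}
\newcommand{\av}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Kr}{\mathcal{K}}
\newcommand{\Co}{\mathcal{C}}
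\newcommand{\He}{\mathcal{H}}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Van}{\operatorname{Van}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\dens}{\operatorname{dens}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Saturation and approximation of Kronecker coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Kronecker coefficients are the branching multiplicities from $GL(nm)$ to $GL(n)\times GL(m)$. They are not saturated, they do not count the lattice points in the slices of a convex cone, and it is NP-hard to decide whether they are positive. We show that a translation of polynomial size removes all three obstacles. For partitions with at most $n$, $m$ and $l$ parts, we give an explicit triple of size at most $3nml(n+m+l)$ whose sum with any triple in the Kronecker cone has a positive coefficient. Up to translation by this triple, the Kronecker function counts lattice points in convex bodies. We then give a classical randomized algorithm that approximates every Kronecker coefficient up to a translation, in time polynomial in the size and the number of parts. Outside a boundary layer of polynomial width, it has relative error $\eps$. The proofs use the Frobenius trace in positive characteristic and Yau's solution of the complex Monge--Amp\`ere equation.

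\noindent{\bf 2020 Subject classification:} 05E10, 14M25, 32W20, 68W20
\end{abstract}

\section{Introduction}

An irreducible representation of $GL(nm)$ splits when it is restricted to the subgroup $GL(n)\times GL(m)$. The multiplicities are the \emph{Kronecker coefficients}, given in terms of Schur polynomials by
\[
s_\lambda[XY]=\sum_{\mu,\nu}g_{\mu,\nu,\lambda}\,s_\mu[X]\,s_\nu[Y].
\]
In quantum information theory, these numbers determine which spectra the three marginals of a pure state can have \cite{CHM,Kl}.

Fix bounds $n,m,l$ on the lengths of $\mu,\nu,\lambda$. The coefficients are symmetric in the three partitions and vanish when $\ell(\lambda)>nm$, so we may assume that $2\le n\le m\le l\le nm$. Let $\Lambda$ be the lattice of triples $\xx=(\mu,\nu,\lambda)\in\ZZ^n\times\ZZ^m\times\ZZ^l$ whose three components have the same sum. This sum is the \emph{size} $|\xx|$. The \emph{Kronecker function} is $g(\xx)=g_{\mu,\nu,\lambda}$, with value zero unless $\xx$ is a triple of partitions. Its support is a finitely generated semigroup, which spans the \emph{Kronecker cone} $\Kr$. A \emph{hole} is a point of $\Kr\cap\Lambda$ where $g$ vanishes.

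The Littlewood--Richardson coefficients count lattice points in polytopes, and their cone has no holes \cite{KT}. On a translate of that cone they can be approximated in randomized polynomial time \cite{Na}. For the Kronecker coefficients the first two statements are false. Moreover, positivity is NP-hard even for input in unary \cite{IMW}, so no polynomial time algorithm approximates all of them within any factor, unless $\mathrm{NP}=\mathrm{RP}$. Mishna, Rosas and Sundaram \cite{MRS} related the Kronecker function to polytopes by writing it as a signed sum of values of a vector partition function, and they asked where the holes are.

In this work we show that all three properties hold up to a small translation. We construct an explicit triple of partitions $\sh$, depending only on $n,m,l$, with
\[
|\sh|\le 3nml(n+m+l-2).
\]
Our first main result (Theorem~\ref{thm:saturation}) is the saturation property
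\[
\xx\in\Kr\cap\Lambda\quad\Longrightarrow\quad g(\xx+\sh)>0.
\]
Thus every hole lies within polynomial distance of the boundary of the cone. The same theorem provides a convex cone $\Co$ such that the number $p_\Co(\xx)$ of lattice points in its slice over $\xx$ satisfies
\[
g(\xx)\le p_\Co(\xx)\le g(\xx+\sh)\qquad\text{for all }\xx\in\Lambda.
\]
Our second main result (Theorem~\ref{thm:algorithm}) is a classical randomized algorithm. Given any triple of partitions $\xx$, it runs in time polynomial in $l$, $|\xx|$ and $1/\eps$, and returns a number $G$ that with high probability satisfies
\[
(1-\eps)\,g(\xx)\le G\le(1+\eps)\,g(\xx+4\sh).
\]
The two bounds nearly agree once $\xx$ is polynomially far inside the cone. For size $N\gg l^8/\eps$, we obtain $g(\xx)$ with relative error $\eps$ for almost all triples in the cone, even when the input is in binary (Corollary~\ref{cor:most}). The number of parts is unbounded in all of these statements.

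The paper is organized as follows. Section~\ref{sec:convex} collects what we need about convex bodies and semigroups. In Section~\ref{sec:cone} we construct $\Co$ from the leading monomials of highest weight vectors and prove saturation. The main idea is to extract an approximate $p$-th root of a highest weight vector modulo a large prime $p$. In Section~\ref{sec:approx} we express the volumes of the slices of $\Co$ through the marginals of a random tensor, and show that tensors with nearly prescribed marginals can be sampled in polynomial time. This sampling problem is not convex. We solve it with an entropy inequality (Theorem~\ref{thm:entropy}), whose analytic lemmas are in the Appendix.

Finite generation implies that some translate of $\Kr$ is free of holes, but it gives no polynomial bound on the translation; see \cite{KK}, and \cite{Ma} for the Kronecker semigroup. The cone $\Co$ is an instance of a construction of Okounkov \cite{Ok}, which describes multiplicities in the limit of large dilations. What is new is a comparison valid for every triple, with polynomial dependence on the number of parts. Exact polynomial time algorithms are known when the number of parts is fixed \cite{CDW,PP}; see also \cite{BVW,MT} and the polyhedral formula of Fei and Xue \cite{FX} for $n=m=2$. Lauda and Panova \cite{LP} recently found a positive rule when one partition has two rows, and Slonim \cite{Sl} obtained relative asymptotics when the three representations of the symmetric group have large dimension. Quantum algorithms give additive approximations of normalized coefficients \cite{BCGHZ}, and tensor scaling decides approximate membership in $\Kr$ \cite{BFGOWW}. The closest predecessors of our algorithm are those of Dyer, Kannan and Mount \cite{DKM} for contingency tables with large margins, and of Narayanan \cite{Na} for Littlewood--Richardson coefficients. Both start from explicit polytopes, which are not available here.

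\section{Convex bodies and semigroups}\label{sec:convex}

The two lemmas of this section are standard. The example that follows them explains why a translation is needed.

Let $\Co\subset\RR^D$ be a closed convex cone, and let $A$ be a homomorphism from $\ZZ^D$ onto a lattice, extended linearly to $\RR^D$. Assume that the \emph{slices} $\Co_\xx=\{z\in\Co:Az=\xx\}$ are bounded, and that $L=\ZZ^D\cap\ker A$ has rank $d\ge1$. Write $p_\Co(\xx)$ for the number of integer points of $\Co_\xx$. Write $\vol(\xx)$ for its $d$-dimensional volume, normalized so that $L$ has covolume one. When $\Co$ is the positive orthant, $p_\Co$ is the vector partition function of $A$.

The function $\vol$ is homogeneous of degree $d$. Since $\Co_\xx+\Co_{\xx'}\subset\Co_{\xx+\xx'}$, the Brunn--Minkowski inequality gives
\begin{equation}\label{eq:BM}
\vol(\xx+\xx')^{1/d}\ge\vol(\xx)^{1/d}+\vol(\xx')^{1/d}\qquad\text{for }\xx,\xx'\in A\Co .
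\end{equation}
In particular, adding an element of $A\Co$ never decreases $\vol$, and $\vol$ is continuous away from the boundary of $A\Co$. A \emph{tile} is a translate of the half-open parallelepiped spanned by a basis of $L$.

\begin{lemma}\label{lem:tile}
Let $\xx,\bb\in A\ZZ^D$, and suppose that $\Co_\bb$ contains a tile $\Pi$. Then
\[
p_\Co(\xx)\le\vol(\xx+\bb)\qquad\text{and}\qquad\vol(\xx)\le p_\Co(\xx+\bb).
\]
If $\Co_\xx$ is nonempty, then $p_\Co(\xx+\bb)\ge1$.
\end{lemma}

\begin{proof}
The sets $z+\Pi$, for $z\in\Co_\xx\cap\ZZ^D$, are disjoint subsets of $\Co_{\xx+\bb}$ of volume one. This gives the first inequality. For any real point $z\in\Co_\xx$, the tile $z+\Pi\subset\Co_{\xx+\bb}$ contains an integer point. Hence $\Co_\xx$ is covered by the sets $z'-\Pi$ with $z'\in\Co_{\xx+\bb}\cap\ZZ^D$. This gives the other two claims.
\end{proof}

The second lemma goes back to Khovanskii; see \cite{KK}.

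\begin{lemma}\label{lem:semigroup}
Let $S$ be a semigroup that generates $\ZZ^D$ as a group. Let $z,z'\in\ZZ^D$, with $z$ in the interior of the closed convex cone spanned by $S$. Then some finitely generated subsemigroup of $S$ contains $pz+z'$ for all large integers $p$.
\end{lemma}

\begin{proof}
Choose a finitely generated $S'\subset S$ that generates $\ZZ^D$ and whose cone has $z$ in its interior. Take integer parts of the coefficients in a nonnegative combination of the generators. This shows that every integer point of the cone of $S'$ lies in $(S'\cup\{0\})+R$, for a fixed finite set $R\subset\ZZ^D$. Each element of $R$ is a difference of elements of $S'$, so there is $z_0\in S'$ with $z_0+R\subset S'$. For large $p$ the point $pz+z'-z_0$ is in the cone of $S'$, and then $pz+z'\in S'$.
\end{proof}

\begin{example}[No convex cone gives the exact values]\label{ex:BOR}
Let $\xx=((6,6),(7,5),(6,4,2))$. Briand, Orellana and Rosas \cite{BOR} showed that
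\[
g(k\xx)=\begin{cases}k/2+1&\text{if $k$ is even,}\\ (k-1)/2&\text{if $k$ is odd.}\end{cases}
\]
King observed that this is not the Ehrhart function of a rational polytope. Suppose that $g(k\xx)=p_\Co(k\xx)$ for all $k$, for some convex cone $\Co$. The growth is linear, so the points being counted generate a lattice of rank two. The values $k=2$ and $k=3$ both occur, so we can identify this lattice with $\ZZ^2$, with first coordinate $k$. By convexity, the two points with $k=2$ have the form $(2,j)$ and $(2,j+1)$. Half of one of them is an integer point with $k=1$. This contradicts $g(\xx)=0$.
\end{example}

\section{A convex cone for Kronecker coefficients}\label{sec:cone}

From now on we use the abbreviations
\[
M=nml,\qquad r=n+m+l-2,\qquad q=\binom n2+\binom m2+\binom l2,\qquad d=M-q-r.
\]
The lattice $\Lambda$ has rank $r$. When $l=nm$, the number $d$ is the bound of \cite{MRS} on the degree of the Kronecker quasipolynomial.

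A \emph{cell} is a triple $w=(i,j,k)\in[n]\times[m]\times[l]$, and a \emph{tensor} is an array $v=(v_w)$ indexed by the cells. Give the variable $v_w$ the \emph{weight} $\av_w=(e_i,e_j,e_k)\in\Lambda$. Let $U$ be the group of triples $u=(u^1,u^2,u^3)$ of lower unitriangular matrices of orders $n,m,l$. It acts on tensors through $u^1\otimes u^2\otimes u^3$. A \emph{highest weight vector} is a nonzero $U$-invariant polynomial in $\QQ[v]$ that is homogeneous for the weight. By the Cauchy identity, those of weight $\xx$ span a space of dimension $g(\xx)$. Multiplying by a highest weight vector shows that $g(\xx+\xx')\ge g(\xx)$ whenever $g(\xx')>0$.

\subsection{Gaussian elimination for tensors}

We attach three square matrices to a tensor $v$:
\begin{itemize}
\item $B^1=(v_{i1k})$, with rows $i\in[n]$ and columns $k\in[n]$;
\item $B^2=(v_{1jk})$, with rows $j\in[m]$ and columns $k\in[m]$;
\item $B^3=(v_{ijk})$, with rows $k\in[l]$ and with columns indexed by the first $l$ pairs $(i,j)$ in lexicographic order.
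\end{itemize}
For $t=1,2,3$ we have
\begin{equation}\label{eq:transform}
B^t(u\cdot v)=u^t\,B^t(v)\,\tilde u^t,
\end{equation}
where $\tilde u^t$ is upper unitriangular and depends only on the other two components of $u$. Hence the leading principal minor $\Delta^t_a$ of order $a$ in $B^t$ is a highest weight vector. We set $\Delta^t_0=1$, and
\[
D_w=\Delta^1_{i-1}\Delta^2_{j-1}\Delta^3_{k-1}\qquad\text{for }w=(i,j,k).
\]

Call a cell \emph{forbidden} if it lies strictly below the diagonal of one of the three matrices. The forbidden cells are
\[
(i,1,k)\ \text{ with }k<i,\qquad(1,j,k)\ \text{ with }k<j,\qquad(i,j,k)\ \text{ with }k>(i-1)m+j.
\]
These three families are disjoint, so there are $q$ forbidden cells. Let $\Omega$ be the set of the other cells, and let $\Sigma$ be the space of tensors supported on $\Omega$. No diagonal cell of any $B^t$ is forbidden, so each $\Delta^t_a$ restricts to a monomial on $\Sigma$, with coefficient one.

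\begin{lemma}\label{lem:elim}
Over any field, for a generic tensor $v$ there is a unique $u=u(v)\in U$ such that $y=u\cdot v$ lies in $\Sigma$. The map $v\mapsto(u,y)$ is birational and has the following properties.
\begin{enumerate}
\item For $w\in\Omega$, the rational function $y_w$ is $U$-invariant of weight $\av_w$.
\item The functions $\Delta^t_{a-1}u^t_{ab}$ for $b<a$, and $P_w=D_wy_w$ for $w\in\Omega$, are polynomials in $v$ with integer coefficients.
\item The Jacobian determinant of $(u,y)\mapsto v$ is $\pm E$, where $E=\prod_{t,a}\Delta^t_{a-1}$ and $a$ runs over the rows of $B^t$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:transform}, $u\cdot v\in\Sigma$ if and only if each $u^tB^t(v)$ is upper triangular. For row $a$ of $u^t$, this is a linear system in $a-1$ unknowns with determinant $\Delta^t_{a-1}$. So $u$ exists and is unique, and the inverse map is $v=u^{-1}\cdot y$. Cramer's rule gives (2), because $y_{ijk}$ involves only row $i$ of $u^1$, row $j$ of $u^2$ and row $k$ of $u^3$. Uniqueness gives (1), since diagonal matrices normalize $U$ and preserve $\Sigma$.

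Translations of $U$, and the action of $U$ on tensors, have Jacobian one. It therefore suffices to prove (3) at the identity of $U$. There the derivative with respect to $y$ is the inclusion of $\Sigma$, so we only need the derivatives of the forbidden entries with respect to $u$. Since $B^t(y)$ is upper triangular, \eqref{eq:transform} gives
\[
dB^t_{ab}=-\sum_{c<a}du^t_{ac}\,B^t_{cb}(y)\qquad\text{for }b<a.
\]
This system is block diagonal, and the block of row $a$ of $B^t$ has determinant $\pm\Delta^t_{a-1}$.
\end{proof}

\subsection{From highest weight vectors to lattice points}

A highest weight vector $f$ satisfies $f(v)=f(y)$, so it is a polynomial in the variables $y_w$, $w\in\Omega$. Fix a lexicographic order on the monomials in these variables, and let $\ini(f)\in\NN^\Omega$ be the exponent of the leading monomial of $f$. These exponents form a semigroup $S$. It generates the group $\ZZ^\Omega$, because $\ini(P_w)-\ini(D_w)$ is the unit vector $e_w$.

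We regard a point $z\in\RR^\Omega$ as a three-dimensional table, with \emph{margins} $Az=\sum_wz_w\av_w$. The margins of $\ini(f)$ are the weight of $f$. The dimension of a space of polynomials is the number of its leading monomials, so
\begin{equation}\label{eq:count}
g(\xx)=\#\{z\in S:Az=\xx\}.
\end{equation}
Let $\Co\subset\RR_{\ge0}^\Omega$ be the closed convex cone spanned by $S$. Its slices are bounded, and $A\Co=\Kr$.

\begin{example}
Let $n=m=l=2$. The forbidden cells are $211$, $121$ and $112$, and $\Delta^t_1=y_{111}$ for each $t$. Cayley's hyperdeterminant is the highest weight vector
\[
y_{111}^2y_{222}^2+4y_{111}y_{122}y_{212}y_{221}.
\]
If $y_{222}$ is the largest variable, it follows that $z=e_{111}+e_{222}$ lies in $\Co$. The margins of $z$ are the hole $((1,1),(1,1),(1,1))$, so $z\notin S$. On the other hand, $y_{111}^2y_{222}$ is a polynomial in $v$, so $z+e_{111}\in S$.
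\end{example}

In general, one fixed product of minors moves every integer point of $\Co$ into $S$. Let
\[
F=\prod_{w\in[n]\times[m]\times[l]}D_w .
\]

\begin{theorem}\label{thm:conductor}
For every $z\in\Co\cap\ZZ^\Omega$ we have $z+\ini(F)\in S$.
\end{theorem}

This is in the spirit of the theorem of Lipman and Sathaye \cite{LS} that Jacobians multiply an integral closure back into the ring, and of the uniform approximation of linear series in \cite{DEL}. Our tool is the \emph{Frobenius trace}. For a prime $p$ and a list of independent variables $\zeta$, this is the additive map $\Tr_\zeta$ on $\FF_p(\zeta)$ determined by $\Tr_\zeta(f_1^pf_2)=f_1\Tr_\zeta(f_2)$ and
\[
\Tr_\zeta(\zeta^{e})=\begin{cases}\zeta^{(e+\one)/p-\one}&\text{if $p$ divides every entry of $e+\one$,}\\0&\text{otherwise.}\end{cases}
\]
Here $\one$ is the all-ones vector. The trace sends polynomials to polynomials. It is the Cartier operator on forms of top degree, which does not depend on the coordinates \cite[Section 1.3]{BK}. Explicitly, if $\FF_p(\zeta)=\FF_p(\zeta')$ and $J=\det(\partial\zeta/\partial\zeta')$, then
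\begin{equation}\label{eq:cartier}
J\,\Tr_\zeta(f)=\Tr_{\zeta'}(Jf).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:conductor}]
Put $e=z+\ini(F)$ and $E'=\prod_{t,a}(\Delta^t_{a-1})^{a-1}$. Row $a$ of $B^t$ has $a-1$ cells below the diagonal, and $\Delta^t_{a-1}$ is a factor of $D_w$ for each of them. Hence $F=E'F'\prod_{w\in\Omega}D_w$, where $F'$ is a product of minors. It follows that
\[
z^*:=e+\one+\ini(E)-\ini(E')=z+\ini(F')+\Big(\ini(E)+\sum_{w\in\Omega}\ini(P_w)\Big).
\]
The vector in parentheses is the sum of all the $\ini(\Delta^t_{a-1})$ and all the $\ini(P_w)$. These lie in $\Co$ and span $\RR^\Omega$. Therefore $z^*$ is in the interior of $\Co$.

By Lemma~\ref{lem:semigroup}, there is a finite set of highest weight vectors with integer coefficients such that, for every large prime $p$, some product $H$ of their powers satisfies
\[
\ini(H)=pz^*+\ini(E')-\ini(E)-\one .
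\]
Take $p$ so large that it divides none of their leading coefficients, and reduce modulo $p$. The polynomial $H^*=E\,(E')^{p-1}H\in\FF_p[y]$ has leading exponent $p(e+\ini(E)+\one)-\one$. The trace preserves the order among the monomials that it does not annihilate. So $\Tr_y(H^*)$ is nonzero, homogeneous for the weight, and has leading exponent $e+\ini(E)$.

By Lemma~\ref{lem:elim}(2), $Q=E'\prod_t\prod_{b<a}u^t_{ab}$ is a polynomial in $v$. Hence so is
\[
f=\Tr_v\big(Q^{p-1}H\big)\in\FF_p[v].
\]
We compute $f$ in the coordinates $(u,y)$. By \eqref{eq:cartier} and Lemma~\ref{lem:elim}(3),
\[
Ef=\Tr_{(u,y)}\Big(H^*\prod_t\prod_{b<a}(u^t_{ab})^{p-1}\Big)=\Tr_y(H^*).
\]
Thus $f$ is a function of $y$ alone. It is therefore $U$-invariant, it has weight $Ae$, and its restriction to $\Sigma$ has leading exponent $e$.

It remains to return to characteristic zero. Consider the following conditions on a polynomial $f$ of weight $Ae$: the identity $f(u\cdot v)=f(v)$ holds with indeterminate $u$ and $v$, the coefficient of $y^e$ in $f|_\Sigma$ is one, and all larger monomials of $f|_\Sigma$ have coefficient zero. They form a finite linear system with integer coefficients, independent of $p$. We have solved it modulo every large prime, so it has a rational solution. Hence $e\in S$.
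\end{proof}

\subsection{The Kronecker cone is saturated up to a translation}

Let $o$ be the cell $(n,m,m)$. The \emph{cross} consists of the $r$ cells of the forms $(i,m,m)$, $(n,j,m)$ and $(n,m,k)$. None of them is forbidden. Their weights form a basis of $\Lambda$, since
\begin{equation}\label{eq:cross}
\xx=\sum_{i\ne n}\mu_i\,\av_{(i,m,m)}+\sum_{j\ne m}\nu_j\,\av_{(n,j,m)}+\sum_{k\ne m}\lambda_k\,\av_{(n,m,k)}+(\mu_n+\nu_m+\lambda_m-2|\xx|)\,\av_o .
\end{equation}
So $A$ maps $\ZZ^\Omega$ onto $\Lambda$, and its kernel $L$ has rank $d$. We have $d\ge1$, because the cell $(1,1,1)\in\Omega$ is not in the cross. From now on $p_\Co$ and $\vol$ refer to this cone and this map.

\begin{definition}\label{def:shift}
Let $\sh_1$ be the weight of $F$, let $\sh_2$ be the weight of $\prod_{w\in\Omega}(P_wP_o^2)$, and put $\sh=\sh_1+\sh_2$. A triple $\xx$ has \emph{depth at least $t$} if $\xx-t\sh\in\Kr$.
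\end{definition}

The weight of $\Delta^t_a$ is the sum of the weights of the first $a$ diagonal cells of $B^t$, so $\sh$ is computable in polynomial time. Since $\deg D_w=i+j+k-3$ and $\deg P_w=i+j+k-2$, we have
\[
|\sh|\le\tfrac12M(r-1)+\tfrac12M(r+1)+2Mr=3Mr .
\]

\begin{theorem}\label{thm:saturation}
For every $\xx\in\Lambda$ the following hold.
\begin{enumerate}
\item If $\xx\in\Kr$, then $g(\xx+\sh)>0$.
\item $g(\xx)\le p_\Co(\xx)\le g(\xx+\sh)$.
\item $\vol(\xx-\sh)\le g(\xx)\le\vol(\xx+\sh)$.
\end{enumerate}
\end{theorem}

\begin{proof}
By \eqref{eq:count} and Theorem~\ref{thm:conductor},
\begin{equation}\label{eq:sandwich}
g(\xx)\le p_\Co(\xx)\le g(\xx+\sh_1).
\end{equation}
This gives (2), as $g(\sh_2)>0$.

Next we find a tile in $\Co_{\sh_2}$. For $w=(i,j,k)\in\Omega$, the two tables
\[
z_w=e_w+2e_o\qquad\text{and}\qquad z'_w=e_{(i,m,m)}+e_{(n,j,m)}+e_{(n,m,k)}
\]
have the same margins. They are equal when $w$ is in the cross, and the remaining $d$ differences $z_w-z'_w$ form a basis of $L$. Hence the points $\sum_w(\theta_wz_w+(1-\theta_w)z'_w)$, with $0\le\theta_w<1$, form a tile $\Pi$. Its points are nonnegative tables, all with the same margins.

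Consider the linear map $e_w\mapsto\ini(P_w)=e_w+\ini(D_w)$. It sends nonnegative tables into $\Co$. The vector $\ini(D_{ijk})$ is the sum of a function of $i$, a function of $j$ and a function of $k$. So the amount by which this map moves a table depends only on the margins of the table, and the map acts on $\Pi$ as a translation. The image is a tile in $\Co_{\sh_2}$.

Now combine Lemma~\ref{lem:tile} with \eqref{eq:sandwich}. If $\xx\in\Kr$, then $1\le p_\Co(\xx+\sh_2)\le g(\xx+\sh)$, which is (1). For (3),
\[
\vol(\xx-\sh)\le p_\Co(\xx-\sh_1)\le g(\xx)\le p_\Co(\xx)\le\vol(\xx+\sh_2)\le\vol(\xx+\sh).\qedhere
\]
\end{proof}

\begin{remark}[The translation must grow as a power of $l$]
Let $n=m=l$ and $\xx=((1^l),(1^l),(1^l))$. This triple is in $\Kr$, because the diagonal tensor has uniform marginals \cite{CHM}. Suppose that $\sh'$ is a triple of partitions and that $\xx+\sh'=(\mu,\nu,\lambda)$ has a positive coefficient. Conjugating $\mu$ and $\nu$ does not change the coefficient, so $l=\ell(\lambda)\le\mu_1\nu_1\le(1+|\sh'|)^2$. The least size of a translation that satisfies Theorem~\ref{thm:saturation}(1) thus lies between $\sqrt l-1$ and $9l^4$.
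\end{remark}

\subsection{The Kronecker function away from the boundary}

We first record that there is room around $\sh$ in the cone.

\begin{lemma}\label{lem:room}
Let $w$ run over the cross. Then $\sh+\sum_w\theta_w\av_w\in\Kr$ whenever $-r\le\theta_o\le1$ and $|\theta_w|\le1$ for $w\ne o$. In particular, $\sh+\xi\in\Kr$ for every real triple $\xi$ of size zero with $\|\xi\|_1\le1$, and each partition in $\sh$ has distinct entries.
\end{lemma}

\begin{proof}
In the product $F\prod_{w\in\Omega}(P_wP_o^2)$ we may replace a factor $D_w$ by $P_w$, or a factor $P_w$ by $D_w$. This changes the weight by $\pm\av_w$. The factor $P_o$ occurs at least $r$ times. So every vertex of the box in the statement is the weight of a highest weight vector. The second claim follows from \eqref{eq:cross}. For the last, take $\xi=(e_{i+1}-e_i)/2$ in one component.
\end{proof}

\begin{corollary}\label{cor:deep}
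Let $t$ and $N$ be positive integers.
\begin{enumerate}
\item If $\xx\in\Lambda$ has depth at least $t$, then
\[
(1-1/t)^d\vol(\xx)\le g(\xx)\le(1+1/t)^d\vol(\xx).
\]
\item Among the points of $\Kr\cap\Lambda$ of size $N$, all but a fraction $(t+2)r|\sh|/N$ have depth at least $t$. In particular, the proportion of holes is $O(l^5/N)$.
\item For $\xx,\xx'\in\Kr\cap\Lambda$ we have $g(\xx+\xx'+3\sh)^{1/d}\ge g(\xx)^{1/d}+g(\xx')^{1/d}$.
\end{enumerate}
\end{corollary}

\begin{proof}
In (1) we have $\xx/t-\sh\in\Kr$. So $\vol(\xx+\sh)\le\vol(\xx+\xx/t)$ and $\vol(\xx-\sh)\ge\vol(\xx-\xx/t)$, and we apply Theorem~\ref{thm:saturation}(3). Part (3) follows from the same theorem and \eqref{eq:BM}, applied to $\xx+\sh$ and $\xx'+\sh$.

For (2), slice the cone $\Kr$ by size. The slice of size $N$ has volume $cN^{r-1}$, for some $c>0$. Let $K(N)$ be its number of lattice points. By Lemma~\ref{lem:room}, the slice of size $|\sh|$ contains a tile spanned by the vectors $\av_w-\av_o$. We may assume $N\ge(t+2)|\sh|$. There are $K(N-t|\sh|)$ points of size $N$ and depth at least $t$, and Lemma~\ref{lem:tile} gives
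\[
\frac{K(N-t|\sh|)}{K(N)}\ge\left(\frac{N-(t+1)|\sh|}{N+|\sh|}\right)^{r-1}\ge1-\frac{(t+2)r|\sh|}{N}.
\]
A point of depth at least one is not a hole.
\end{proof}

\section{Approximating the Kronecker function}\label{sec:approx}

By Theorem~\ref{thm:saturation}, it remains to estimate $\vol$. We have no membership test for $\Co$, so the usual algorithms for the volume of a convex body do not apply. We work with tensors instead.

\subsection{The marginals of a random tensor}

Let $\Sph$ be the unit sphere in the space $\CC^M$ of complex tensors, with its uniform probability measure $\sigma_0$. The \emph{marginals} of $v\in\Sph$ are the three matrices $\rho(v)=(\rho^1,\rho^2,\rho^3)$, where $\rho^1_{ii'}=\sum_{j,k}v_{ijk}\overline{v_{i'jk}}$, and similarly for the other two. They belong to the affine space $\He$ of triples of Hermitian matrices of trace one. We give $\He$ the Hilbert--Schmidt distance and the corresponding Lebesgue measure. For $Y\in\He$, let $\spec Y$ be the triple of spectra, each in decreasing order. Finally, let
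\[
\Van(\xx)=\prod_{i<i'}(\mu_i-\mu_{i'})\prod_{j<j'}(\nu_j-\nu_{j'})\prod_{k<k'}(\lambda_k-\lambda_{k'}).
\]
The next statement is the classical relation between multiplicities and Duistermaat--Heckman measures \cite{He,CDKW}. We include the derivation because we need the constant.

\begin{proposition}\label{prop:density}
If $v$ has law $\sigma_0$, then $\rho(v)$ has density
\[
\dens(Y)=\frac{(M-1)!}{(2\pi)^q\sqrt M}\cdot\frac{\vol(\spec Y)}{\Van(\spec Y)} .
\]
\end{proposition}

\begin{proof}
Let $V_\xx$ be the irreducible representation of $GL(n)\times GL(m)\times GL(l)$ indexed by $\xx$. Choose $\xx$ of size $N$ with probability $g(\xx)\dim V_\xx/\dim\mathrm{Sym}^N\CC^M$. Let $Y_N\in\He$ be a uniformly random triple with spectrum $\xx/N$. Fix a triple $H$ of real diagonal matrices. By the Weyl character formula and the Harish-Chandra--Itzykson--Zuber integral, the character of $\mathrm{Sym}^N\CC^M$ at $e^{H/N}$, divided by the dimension, is $\EE\,e^{\langle H,Y_N\rangle}+o(1)$. This normalized character is also a Riemann sum for $\EE\,e^{\langle H,\rho(v)\rangle}$, because $(|v_w|^2)_w$ is uniform on the simplex. The laws involved are invariant under conjugation and have uniformly bounded support. Hence $Y_N$ converges in law to $\rho(v)$.

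Let $\boldsymbol\delta$ be the triple of staircases, so that $\dim V_\xx=\Van(\xx+\boldsymbol\delta)/\Van(\boldsymbol\delta)$. We have $\dim\mathrm{Sym}^N\CC^M\sim N^{M-1}/(M-1)!$ and $M-1=d+q+(r-1)$. By Theorem~\ref{thm:saturation}(3), $g(\xx)/N^d$ lies between the two values $\vol((\xx\pm\sh)/N)$. Passing to the limit, $\spec\rho(v)$ has law
\[
(M-1)!\,\vol(\xx)\,\frac{\Van(\xx)}{\Van(\boldsymbol\delta)}\,d\xx ,
\]
where $d\xx$ is Lebesgue measure on $\{|\xx|=1\}$, normalized by the lattice of triples of size zero. That lattice has Euclidean covolume $\sqrt M$. So by the Weyl integration formula, the image under $\spec$ of Lebesgue measure on $\He$ is $(2\pi)^q\sqrt M\,\Van(\xx)^2\,d\xx/\Van(\boldsymbol\delta)$. The density is the quotient of these two measures.
\end{proof}

This density can be exponentially small, so it cannot be estimated by drawing uniform tensors. Let $c\in\He$ be a triple of diagonal matrices with nonnegative entries, and let $\beta\ge0$. Define
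\[
W(v)=\beta\,\|\rho(v)-c\|^2,\qquad Z(\beta)=\int_\Sph e^{-W}d\sigma_0,\qquad d\sigma_\beta=\frac{e^{-W}}{Z(\beta)}\,d\sigma_0 .
\]
Up to normalization, $Z(\beta)$ is a Gaussian average of the density around $c$. Two positive semidefinite matrices of trace one are at distance at most $\sqrt2$, so $0\le W\le6\beta$. We write
\[
\Theta=2M+6\beta .
\]

\subsection{An entropy inequality}

Let $K=U(n)\times U(m)\times U(l)$ be the product of the unitary groups, and let $T$ be its diagonal torus. Kirwan \cite{Ki} showed that the fibers of a moment map, such as $\rho$, are connected. The next theorem is a quantitative statement of this kind: the measure $\sigma_\beta$ has no narrow bottleneck.

\begin{theorem}\label{thm:entropy}
Suppose that, in each matrix of $c$, any two diagonal entries differ by at least $\gamma>0$. Let $f$ be a smooth positive $T$-invariant function on $\Sph$ with $\int f\,d\sigma_\beta=1$. Then
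\[
\int f\log f\,d\sigma_\beta\le\frac{\Theta^2}{\sqrt\gamma}\left(\int|\nabla f|^4\,d\sigma_\beta\right)^{1/4}.
\]
\end{theorem}

The proof follows the plan of the transport proof of the logarithmic Sobolev inequality \cite{CE}, with a K\"ahler potential in place of a convex function. Auxiliary Monge--Amp\`ere equations were used to bound Green's functions and Sobolev constants in \cite{GPSS,GT}. Equations weighted by the moment map of a torus were studied in \cite{BW}.

We first describe the K\"ahler manifold. Let $\PP$ be the projective space of tensors, with the Fubini--Study metric obtained as the quotient of the round metric on $\Sph$. Let $\Or\cong K/T$ be the orbit of $c$ under conjugation, with its Kirillov--Kostant--Souriau metric. Consider the $2q$ skew-Hermitian matrices $E_{ab}-E_{ba}$ and $i(E_{ab}+E_{ba})$, with $a<b$, taken in the three factors. The tangent vectors that they generate at $c$ form an orthogonal basis, with squared lengths $|c_{aa}-c_{bb}|\ge\gamma$. Put
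\[
X=\PP\times\Or,\qquad\Phi([v],\xi)=\rho(v)-\xi .
\]
For the appropriate sign of the complex structure on $\Or$, the product $X$ is a compact K\"ahler manifold, with form $\omega$ and complex dimension $D=M-1+q<2M$, on which $K$ acts with moment map $\Phi$. This is the usual shifting trick. We use it in the following form: for each linear coordinate $\Phi_a$ of $\Phi$, there is a vector field $Y_a$ generated by $K$ with $\iota_{Y_a}\omega=d\Phi_a$.

Restriction to $\PP\times\{c\}$ identifies the $K$-invariant functions on $X$ with the $T$-invariant functions on $\Sph$. It preserves smoothness and uniform averages, and it identifies $\beta\|\Phi\|^2$ with $W$. Let $\sigma$ be the probability measure on $X$ proportional to $e^{-W}\omega^D$. It corresponds to $\sigma_\beta$. The operator $\mathcal L\psi=\Delta\psi-\langle\nabla W,\nabla\psi\rangle$, where $\Delta$ is now the Laplacian, satisfies
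\[
\int f\,\mathcal L\psi\,d\sigma=-\int\langle\nabla f,\nabla\psi\rangle\,d\sigma .
\]
Write $d^c\psi=\iota_{\nabla\psi}\omega$, so that $dd^c=2i\partial\bar\partial$. Call $\psi$ \emph{admissible} if it is smooth and $K$-invariant, $\max\psi=-1$, and $\omega_\psi=\omega+dd^c\psi$ is a K\"ahler form. For admissible $\psi$ define
\[
\Phi_\psi=\Phi+d\Phi(\nabla\psi),\qquad W_\psi=\beta\|\Phi_\psi\|^2,\qquad f_\psi=e^{W-W_\psi}\,\frac{\omega_\psi^D}{\omega^D}.
\]

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
Regard $f$ as a function on $X$. Lemmas~\ref{lem:moser} and~\ref{lem:gradient} in the Appendix show that every admissible $\psi$ satisfies
\[
\log f_\psi\le\mathcal L\psi\qquad\text{and}\qquad\|\nabla\psi\|_{L^{4/3}(\sigma)}\le\Theta^{3/2}.
\]
By H\"older's inequality,
\[
\int f\log f_\psi\,d\sigma\le-\int\langle\nabla f,\nabla\psi\rangle\,d\sigma\le\Theta^{3/2}\,\|\nabla f\|_{L^4(\sigma)} .
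\]
By Lemma~\ref{lem:yau}, $\log f_\psi$ can be made arbitrarily close to $\log f$ in $L^1$. So the same bound holds for $\int f\log f\,d\sigma$.

It remains to compare the gradients on $X$ and on $\Sph$. Let $Y$ be one of the $2q$ matrices above. By invariance, the derivative of $f$ at $([v],c)$ along $\Or$ in the direction of $Y$ is minus its derivative along $\PP$ in the direction $Yv$. We have $|Yv|\le1$. Hence the squared gradient on $X$ is at most $1+2q/\gamma\le\Theta/\gamma$ times the squared gradient on $\Sph$.
\end{proof}

\subsection{Sampling tensors with prescribed marginals}

\begin{theorem}\label{thm:sampling}
Let $c\in\He$ be a triple of diagonal matrices with nonnegative rational entries, let $\beta\ge1$ be an integer, and let $0<\eps<1$. In time polynomial in $M$, $\beta$, $1/\eps$ and the bit length of $c$, a randomized algorithm can
\begin{enumerate}
\item sample from $\sigma_\beta$ within total variation distance $\eps$, up to rounding of the output;
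\item compute $Z(\beta)$ within a factor $1\pm\eps$, with probability at least $3/4$.
\end{enumerate}
\end{theorem}

We use the proximal sampler of Lee, Shen and Tian \cite{LST}. As in \cite{BCESZ}, the density of the chain has a small gradient after polynomially many steps, with no convexity assumption. Theorem~\ref{thm:entropy} turns this into mixing.

\begin{proof}
Let $c_0\in\He$ have diagonals proportional to $(n,\dots,1)$, $(m,\dots,1)$ and $(l,\dots,1)$, arranged in the same order as the entries of $c$. Replacing $c$ by $(1-\theta)c+\theta c_0$ changes $W$ by at most $12\beta\theta$. Taking $\theta=\eps/(100\beta)$, we may assume that Theorem~\ref{thm:entropy} applies with $1/\gamma$ polynomially bounded.

\smallskip\noindent\textbf{Step 1: the Markov chain.}
Fix a step size $h>0$, and let $\zeta$ be a standard Gaussian vector in $\CC^M=\RR^{2M}$. From $v\in\Sph$, draw $z=v+h\zeta$. Then move to a point $v'\in\Sph$ drawn with density proportional to
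\begin{equation}\label{eq:back}
\exp\big(-W(v')-|v'-z|^2/(2h^2)\big).
\end{equation}
This is the conditional law of $v$ given $z$ when $v$ has law $\sigma_\beta$. So the chain preserves $\sigma_\beta$. Expectations below refer to this stationary pair $(v,z)$.

Suppose that the initial law has a $T$-invariant density $f_0$ with respect to $\sigma_\beta$, with values in $[1/e,e]$. The density $f_t$ after $t$ steps satisfies
\[
f_{t+1}(v)=\EE_\zeta\,F_t(v+h\zeta),\qquad\text{where }F_t(z)=\EE[f_t(v)\mid z].
\]
So $f_{t+1}$ is smooth and $T$-invariant, with values in $[1/e,e]$. Let $V_t(v)\le e^2$ be the variance of $F_t(v+h\zeta)$ over $\zeta$. Differentiating the Gaussian kernel gives $\nabla f_{t+1}(v)=h^{-1}\EE_\zeta[\zeta\,F_t(v+h\zeta)]$ in $\RR^{2M}$. By Bessel's inequality, $|\nabla f_{t+1}|^2\le V_t/h^2$. Also,
\[
\EE\,V_t=\EE\,F_t^2-\EE\,f_{t+1}^2\le\EE\,f_t^2-\EE\,f_{t+1}^2 .
\]
Summing over the first $\tau$ steps, we find $t<\tau$ with $\EE\,V_t\le e^2/\tau$. For this $t$ we have $\EE\,|\nabla f_{t+1}|^4\le e^4/(h^4\tau)$. Relative entropy does not increase along a Markov chain, so Theorem~\ref{thm:entropy} gives
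\[
\int f_\tau\log f_\tau\,d\sigma_\beta\le\frac{e\,\Theta^2}{\sqrt\gamma\,h\,\tau^{1/4}} .
\]
By Pinsker's inequality, total variation distance $\eps'$ is reached after a number of steps polynomial in $\Theta$, $1/\gamma$, $1/h$ and $1/\eps'$.

\smallskip\noindent\textbf{Step 2: carrying out one step.}
To sample from \eqref{eq:back}, propose $v'\in\Sph$ with density proportional to $\exp(-|v'-z|^2/(2h^2))$. This law is symmetric about the axis of $z$, and the angle with the axis has an explicit density in one variable, so it can be sampled in polynomial time. Accept $v'$ with probability $\min(1,e^{W(v)-W(v')-1})$, and otherwise propose again. If $\lceil h^{-2}\rceil$ proposals are rejected, stay at $v$.

Put $\eta=1/(3\Theta)$. We have $\|\rho(v)-\rho(v')\|\le2\sqrt3\,|v-v'|$, so $W$ is $17\beta$-Lipschitz. Thus $|W(v)-W(v')|\le1$ on the cap $|v'-v|\le\eta$. On this cap the acceptance probability equals the correct weight $e^{W(v)-W(v')-1}$, and it is at least $e^{-2}$. Off the cap, both are at most $e^{6\beta}$.

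With probability at least $1-2^Me^{-\eta^2/(64h^2)}$ we have $|z-v|\le\eta/4$. In that case, points off the cap are at distance at least $3\eta/4$ from $z$. Points within $\eta/4$ of $v$ are at distance at most $\eta/2$ from $z$, and they have $\sigma_0$-measure at least $(\eta/12)^{2M}$. So a proposal falls off the cap with probability at most $(12/\eta)^{2M}e^{-5\eta^2/(32h^2)}$. Altogether, one step is carried out with total variation error at most
\[
\exp\big(O(\Theta^2)-\eta^2/(64h^2)\big).
\]
Take $1/h$ to be a sufficiently large polynomial in $\Theta$, $1/\gamma$ and $1/\eps$. The sum of these errors over polynomially many steps is then negligible. Rounding is also harmless: moving $v$ by a distance $\kappa$ changes the law of $z$ by at most $\kappa/h$ in total variation. So polynomially many bits suffice.

\smallskip\noindent\textbf{Step 3: annealing.}
Let $\beta_j=j/6$ for $0\le j\le6\beta$. The density of $\sigma_{\beta_j}$ with respect to $\sigma_{\beta_{j+1}}$ is $T$-invariant, with values in $[1/e,e]$. Start from $\sigma_0$ and run the chain for $\beta_1,\beta_2,\dots$ in turn. By Step 1, each stage takes $\sigma_{\beta_j}$ to within $\eps'$ of $\sigma_{\beta_{j+1}}$. Markov chains contract total variation distance, so the errors of the stages add. This proves (1).

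For (2), note that $Z(0)=1$ and
\[
\frac{Z(\beta_{j+1})}{Z(\beta_j)}=\int e^{-\|\rho(v)-c\|^2/6}\,d\sigma_{\beta_j}.
\]
The integrand lies in $[1/e,1]$. By (1) and Hoeffding's inequality, polynomially many independent samples give each of the $6\beta$ ratios within a factor $1\pm\eps/(50\beta)$, with total failure probability at most $1/4$. We multiply the estimates.
\end{proof}

\subsection{A polynomial time algorithm for Kronecker coefficients}

The parameter $k$ below trades accuracy for speed. The statement in the Introduction is the case $k=1$.

\begin{theorem}\label{thm:algorithm}
There is a randomized algorithm with the following property. Its input is a triple of partitions $\xx\in\Lambda$ of size $N$, an integer $1\le k\le N$, and $0<\eps<1$. In time polynomial in $l$, $N/k$, $\log N$ and $1/\eps$, it returns a number $G$ such that, with probability at least $3/4$,
\[
(1-\eps)\,g(\xx)\le G\le(1+\eps/2)\,g(\xx+4k\sh).
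\]
If $\xx$ has depth at least $25dk/\eps$, these bounds imply $(1-\eps)\,g(\xx)\le G\le(1+\eps)\,g(\xx)$.
\end{theorem}

\begin{proof}
Put $\bb=\xx+2k\sh$, and let $c\in\He$ be the diagonal triple with spectrum $\bb/|\bb|$. Set
\[
\eta=\frac{\eps k}{20M^2|\bb|},\qquad\Gamma=\frac{(2\pi)^q\sqrt M}{(M-1)!}\;|\bb|^d\,\Van(\bb/|\bb|).
\]
Suppose that $Y\in\He$ and $\|Y-c\|\le\eta$. By the Hoffman--Wielandt inequality, $|\bb|\spec Y=\bb+\xi$, where $\xi$ has size zero and $\|\xi\|_1\le\eps k/(20M)$. Proposition~\ref{prop:density} gives
\[
\Gamma\dens(Y)=\vol(\bb+\xi)\,\frac{\Van(\bb)}{\Van(\bb+\xi)} .
\]
By Lemma~\ref{lem:room}, each of the $q<M$ factors of $\Van(\bb)$ is at least $2k$. So the fraction lies within $\eps/10$ of one. The same lemma shows that $k\sh\pm\xi\in\Kr$. Hence, by Theorem~\ref{thm:saturation}(3),
\[
g(\xx)\le\vol(\xx+k\sh)\le\vol(\bb+\xi)\le\vol(\xx+3k\sh)\le g(\xx+4k\sh).
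\]

Let $a=\frac12\dim\He$, and choose an integer $\beta$ with
\[
\frac{a}{\beta\eta^2}\le\frac\eps{10}\qquad\text{and}\qquad\Gamma\,(\beta/\pi)^ae^{-\beta\eta^2}\le\frac\eps{10}.
\]
We have $|\bb|/k=N/k+2|\sh|$ and $\log\Gamma\le O(M\log|\bb|)$. So $\beta$ can be taken polynomial in $l$, $N/k$, $\log N$ and $1/\eps$. Consider
\[
G_0=\Gamma\,(\beta/\pi)^aZ(\beta)=\int_\He\Gamma\dens(Y)\,(\beta/\pi)^ae^{-\beta\|Y-c\|^2}\,dY .
\]
By Markov's inequality and the first condition on $\beta$, the Gaussian in this integral has mass at least $1-\eps/10$ on the ball $\|Y-c\|\le\eta$. By the second condition, the complement of the ball contributes at most $\eps/10$ to $G_0$. Therefore
\[
(1-\eps/5)\,g(\xx)\le G_0\le(1+\eps/10)\,g(\xx+4k\sh)+\eps/10 .
\]

The algorithm estimates $G_0$ within a factor $1\pm\eps/10$, by Theorem~\ref{thm:sampling}. It returns zero if the estimate is less than $1/2$, and otherwise returns the estimate. If $g(\xx)\ge1$, the estimate exceeds $1/2$, and the lower bound follows. If $g(\xx+4k\sh)=0$, the output is zero. Otherwise the output is at most $(1+\eps/10)(1+\eps/5)\,g(\xx+4k\sh)$, and the upper bound follows.

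Finally, let $t=25d/\eps$ and suppose that $\xx$ has depth at least $tk$. Then $\xx/t-k\sh\in\Kr$, so
\[
g(\xx+4k\sh)\le\vol(\xx+5k\sh)\le(1+5/t)^d\vol(\xx),\qquad g(\xx)\ge(1-1/t)^d\vol(\xx).
\]
Hence $g(\xx+4k\sh)\le e^{6d/(t-1)}g(\xx)\le e^{\eps/4}g(\xx)$. We conclude with $(1+\eps/2)e^{\eps/4}\le1+\eps$.
\end{proof}

\begin{corollary}\label{cor:most}
Let $0<\alpha,\eps<1$ and $N\ge800\,l^8/(\alpha\eps)$. For all but a fraction $\alpha$ of the triples $\xx$ of size $N$ in the Kronecker cone, $g(\xx)$ is positive and can be computed within a factor $1\pm\eps$ in randomized time polynomial in $l$, $\log N$, $1/\alpha$ and $1/\eps$.
\end{corollary}

\begin{proof}
We have $dr|\sh|\le27\,l^8$, so $k=\lfloor\alpha\eps N/(28dr|\sh|)\rfloor$ is at least one and $N/k$ is polynomially bounded. Let $t=\lceil25dk/\eps\rceil$. Then $(t+2)r|\sh|/N\le\alpha$. Apply Corollary~\ref{cor:deep}(2) and Theorem~\ref{thm:algorithm}.
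\end{proof}

\begin{remark}
These results do not give an exact positive formula, and we do not know whether $\Co$ is polyhedral. They give no relative error for triples close to the boundary of $\Kr$, which includes all triples with a repeated part. Some exceptions are unavoidable, by Example~\ref{ex:BOR} and the hardness theorem of \cite{IMW}. It would be interesting to find the least possible size of $\sh$.
\end{remark}

\section{Appendix: Lemmas for the proof of Theorem~\ref{thm:entropy}}

We keep the notation introduced before the proof of Theorem~\ref{thm:entropy}. The first lemma is where the convexity of $\|\cdot\|^2$ is used.

\begin{lemma}\label{lem:moser}
Let $\psi$ be admissible. Then $\int f_\psi\,d\sigma=1$ and $0\le W_\psi\le6\beta$. Moreover,
\[
\mathcal L\psi\ge\log f_\psi\qquad\text{and}\qquad\mathcal L\psi\ge-\Theta .
\]
\end{lemma}

\begin{proof}
The field $\nabla\psi$ commutes with each $Y_a$, and the Lie derivative of $\omega$ along it is $dd^c\psi$. Differentiating $\iota_{Y_a}\omega=d\Phi_a$ along $\nabla\psi$ shows that, for $0\le t\le1$, the map $\Phi_t=\Phi+t\,d\Phi(\nabla\psi)$ is a moment map for the K\"ahler form $\omega_t=\omega+t\,dd^c\psi$.

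We apply Moser's argument. Define a vector field $\xi_t$ by $\iota_{\xi_t}\omega_t=-d^c\psi$. Its flow pulls $\omega_t$ back to $\omega$. The flow also pulls $\Phi_t$ back to $\Phi$, because
\[
d\Phi_{t,a}(\xi_t)=\omega_t(Y_a,\xi_t)=d^c\psi(Y_a)=-\omega(Y_a,\nabla\psi)=-\partial_t\Phi_{t,a}.
\]
Taking $t=1$, we see that $W_\psi$ has the same range as $W$, and that $\int e^{-W_\psi}\omega_\psi^D=\int e^{-W}\omega^D$. These are the first two claims.

Let $\kappa_1,\dots,\kappa_D>0$ be the eigenvalues of $\omega_\psi$ relative to $\omega$. Then $\omega_\psi^D/\omega^D=\prod_i\kappa_i$ and $\Delta\psi=\sum_i(\kappa_i-1)$. Furthermore,
\[
\langle\nabla W,\nabla\psi\rangle=2\beta\,\langle\Phi,\Phi_\psi-\Phi\rangle\le W_\psi-W .
\]
So $\mathcal L\psi\ge\sum_i(\kappa_i-1)+W-W_\psi$. The right side is at least $\log f_\psi$, since $\kappa-1\ge\log\kappa$. It is also at least $-D-6\beta\ge-\Theta$.
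\end{proof}

\begin{lemma}\label{lem:gradient}
Every admissible $\psi$ satisfies $\|\nabla\psi\|_{L^{4/3}(\sigma)}\le\Theta^{3/2}$.
\end{lemma}

\begin{proof}
We have $\mathcal L\log(-\psi)=\mathcal L\psi/\psi-|\nabla\psi|^2/\psi^2$, and the left side has integral zero. Since $\psi\le-1$ and $\mathcal L\psi\ge-\Theta$, it follows that $\int|\nabla\psi|^2\psi^{-2}\,d\sigma\le\Theta$. By H\"older's inequality, it is now enough to prove that $\|\psi\|_{L^4(\sigma)}\le\Theta$.

Let $\varphi$ be the restriction of $\psi+1$ to $\PP\times\{c\}$. By $K$-invariance its maximum is zero, attained at some point $z_0$. A projective line through $z_0$ is a round sphere of area $\pi$. On this line, $(1+\Delta\varphi)/\pi$ is the density of a probability measure $\tau$, because $\omega_\psi$ is positive. Let $s(z,z')\le1$ be the sine of the distance between two points. Green's formula on the line reads
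\[
\varphi(z)=C+\tfrac12\int\log s(z,z')\,d\tau(z'),
\]
and $C\ge0$ because $\varphi(z_0)=0$. By Jensen's inequality, $e^{-2\varphi(z)}\le\int s(z,z')^{-1}d\tau(z')$. When $z$ is uniform on the line, $s(z,z')^2$ is uniform on $[0,1]$. So $e^{-2\varphi}$ has average at most $2$ on every line through $z_0$.

The uniform measure on $\PP$ is a mixture of measures on these lines, each with density $(M-1)s(z,z_0)^{2(M-2)}\le M$ relative to the uniform probability measure on the line. Hence $\int e^{-2\varphi}d\sigma_0\le2M$, and $\int e^{-2\varphi}d\sigma_\beta\le2Me^{6\beta}$. By Markov's inequality,
\[
\sigma\big(|\psi|>1+3\beta+\tfrac12\log(2M)+t\big)\le e^{-2t}\qquad\text{for }t\ge0.
\]
Therefore $\|\psi\|_{L^4(\sigma)}\le1+3\beta+\frac12\log(2M)+2\le\Theta$.
\end{proof}

The last lemma uses Yau's theorem \cite{Yau}. For every smooth real function $\varphi$ on $X$, there is a constant $b$ and a smooth function $\psi$ such that $\omega_\psi$ is K\"ahler and $\omega_\psi^D=e^{b+\varphi}\omega^D$. The function $\psi$ is unique up to an additive constant. By uniqueness, $\psi$ is $K$-invariant when $\varphi$ is. By the implicit function theorem, $\nabla\psi$ varies continuously in the uniform norm as $\varphi$ varies in a finite-dimensional space of smooth functions.

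\begin{lemma}\label{lem:yau}
Let $f$ be a smooth positive $K$-invariant function on $X$ with $\int f\,d\sigma=1$. Then there are admissible functions $\psi_j$ such that $\log f_{\psi_j}\to\log f$ in $L^1$.
\end{lemma}

\begin{proof}
All $L^1$ norms in this proof refer to $\omega^D$; they are equivalent to those for $\sigma$. Choose a finite smooth partition of unity $(\chi_a)$ whose supports have diameter at most $1/j$. Let $R_j\varphi$ be the average over $K$ of
\[
\sum_a\chi_a\,\frac{\int\chi_a\varphi\,\omega^D}{\int\chi_a\,\omega^D}.
\]
The operator $R_j$ has finite rank, and its values are smooth and $K$-invariant. It preserves the bounds $0\le\varphi\le6\beta$ and is a contraction of $L^1$. Also $R_j\varphi\to\varphi$ in $L^1$ for every $K$-invariant $\varphi\in L^1$, since this holds for continuous $\varphi$.

Let $\mathcal D_j$ be the set of functions in the image of $R_j$ with values in $[0,6\beta]$. It is a compact convex subset of a finite-dimensional space. For $\varphi\in\mathcal D_j$, Yau's theorem gives a unique admissible $\psi$ and a constant $b$ with
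\[
\omega_\psi^D=e^{b+\varphi-W}f\,\omega^D .
\]
The map $\varphi\mapsto R_jW_\psi$ is continuous, and it sends $\mathcal D_j$ to itself by Lemma~\ref{lem:moser}. By Brouwer's theorem it has a fixed point. Let $\psi_j$ and $b_j$ correspond to that point, and put $W_j=W_{\psi_j}$. Then
\begin{equation}\label{eq:fixed}
\log f_{\psi_j}=\log f+b_j+(R_jW_j-W_j).
\end{equation}

Since $\Delta\psi_j\ge-D$ and $\int\Delta\psi_j\,\omega^D=0$, the functions $\Delta\psi_j$ are bounded in $L^1$. The operator $\nabla\Delta^{-1}$ is compact on $L^1$, because its kernel is continuous off the diagonal and of order $\operatorname{dist}^{1-2D}$ near it. After passing to a subsequence, $\nabla\psi_j$ therefore converges in $L^1$. So do the uniformly bounded maps $\Phi_{\psi_j}$, and so do the functions $W_j$. It follows that $R_jW_j-W_j\to0$ in $L^1$. These differences are bounded by $6\beta$ in absolute value. Since $\int f_{\psi_j}d\sigma=1$, we obtain
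\[
e^{-b_j}=\int f\,e^{R_jW_j-W_j}\,d\sigma\longrightarrow1 .
\]
The lemma now follows from \eqref{eq:fixed}.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{BCESZ} K. Balasubramanian, S. Chewi, M. Erdogdu, A. Salim and S. Zhang, Towards a theory of non-log-concave sampling: first-order stationarity guarantees for Langevin Monte Carlo, \emph{Proc. COLT}, 2022.

\bibitem{BVW} V. Baldoni, M. Vergne and M. Walter, Computation of dilated Kronecker coefficients, \emph{J. Symbolic Comput.} 84 (2018).

\bibitem{BW} R. Berman and D. Witt Nystr\"om, Complex optimal transport and the pluripotential theory of K\"ahler--Ricci solitons, arXiv:1401.8264.

\bibitem{BCGHZ} S. Bravyi, A. Chowdhury, D. Gosset, V. Havl\'i\v{c}ek and G. Zhu, Quantum complexity of the Kronecker coefficients, \emph{PRX Quantum} 5 (2024).

\bibitem{BOR} E. Briand, R. Orellana and M. Rosas, Reduced Kronecker coefficients and counter-examples to Mulmuley's strong saturation conjecture SH, \emph{Comput. Complexity} 18 (2009).

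\bibitem{BK} M. Brion and S. Kumar, \emph{Frobenius Splitting Methods in Geometry and Representation Theory}, Birkh\"auser, 2005.

\bibitem{BFGOWW} P. B\"urgisser, C. Franks, A. Garg, R. Oliveira, M. Walter and A. Wigderson, Efficient algorithms for tensor scaling, quantum marginals, and moment polytopes, \emph{Proc. FOCS}, 2018.

\bibitem{CDKW} M. Christandl, B. Doran, S. Kousidis and M. Walter, Eigenvalue distributions of reduced density matrices, \emph{Comm. Math. Phys.} 332 (2014).

\bibitem{CDW} M. Christandl, B. Doran and M. Walter, Computing multiplicities of Lie group representations, \emph{Proc. FOCS}, 2012.

\bibitem{CHM} M. Christandl, A. Harrow and G. Mitchison, Nonzero Kronecker coefficients and what they tell us about spectra, \emph{Comm. Math. Phys.} 270 (2007).

\bibitem{CE} D. Cordero-Erausquin, Some applications of mass transport to Gaussian-type inequalities, \emph{Arch. Ration. Mech. Anal.} 161 (2002).

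\bibitem{DEL} J.-P. Demailly, L. Ein and R. Lazarsfeld, A subadditivity property of multiplier ideals, \emph{Michigan Math. J.} 48 (2000).

\bibitem{DKM} M. Dyer, R. Kannan and J. Mount, Sampling contingency tables, \emph{Random Structures Algorithms} 10 (1997).

\bibitem{FX} J. Fei and C. Xue, A polyhedral formula for $n\times2\times2$ Kronecker coefficients via cluster algebras, arXiv:2607.25201.

\bibitem{GT} V. Guedj and T. D. T\^o, K\"ahler families of Green's functions, \emph{J. \'Ec. polytech. Math.} 12 (2025).

\bibitem{GPSS} B. Guo, D. H. Phong, J. Song and J. Sturm, Sobolev inequalities on K\"ahler spaces, preprint, 2023.

\bibitem{He} G. Heckman, Projections of orbits and asymptotic behavior of multiplicities for compact connected Lie groups, \emph{Invent. Math.} 67 (1982).

\bibitem{IMW} C. Ikenmeyer, K. Mulmuley and M. Walter, On vanishing of Kronecker coefficients, \emph{Comput. Complexity} 26 (2017).

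\bibitem{KK} K. Kaveh and A. Khovanskii, Newton--Okounkov bodies, semigroups of integral points, graded algebras and intersection theory, \emph{Ann. of Math.} 176 (2012).

\bibitem{Ki} F. Kirwan, \emph{Cohomology of Quotients in Symplectic and Algebraic Geometry}, Princeton University Press, 1984.

\bibitem{Kl} A. Klyachko, Quantum marginal problem and representations of the symmetric group, arXiv:quant-ph/0409113.

\bibitem{KT} A. Knutson and T. Tao, The honeycomb model of $GL_n(\CC)$ tensor products I: proof of the saturation conjecture, \emph{J. Amer. Math. Soc.} 12 (1999).

\bibitem{LP} A. Lauda and G. Panova, Two-row Kronecker coefficients via Gaussian forests, arXiv:2612.11653.

\bibitem{LST} Y. T. Lee, R. Shen and K. Tian, Structured logconcave sampling with a restricted Gaussian oracle, \emph{Proc. COLT}, 2021.

\bibitem{LS} J. Lipman and A. Sathaye, Jacobian ideals and a theorem of Brian\c{c}on--Skoda, \emph{Michigan Math. J.} 28 (1981).

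\bibitem{Ma} L. Manivel, On the asymptotics of Kronecker coefficients, \emph{J. Algebraic Combin.} 42 (2015).

\bibitem{MRS} M. Mishna, M. Rosas and S. Sundaram, Vector partition functions and Kronecker coefficients, \emph{J. Phys. A} 54 (2021); arXiv:1811.10015.

\bibitem{MT} M. Mishna and S. Trandafir, Estimating and computing Kronecker coefficients: a vector partition function approach, arXiv:2210.12128.

\bibitem{Na} H. Narayanan, Estimating certain non-zero Littlewood--Richardson coefficients, arXiv:1306.4060.

\bibitem{Ok} A. Okounkov, Brunn--Minkowski inequality for multiplicities, \emph{Invent. Math.} 125 (1996).

\bibitem{PP} I. Pak and G. Panova, On the complexity of computing Kronecker coefficients, \emph{Comput. Complexity} 26 (2017).

\bibitem{Sl} Z. Slonim, Kronecker coefficients of large degree and Littlewood--Richardson inequalities, arXiv:2611.11593.

\bibitem{Yau} S.-T. Yau, On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation, I, \emph{Comm. Pure Appl. Math.} 31 (1978).

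\end{thebibliography}

\end{document}
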